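\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true, citecolor=blue, linkcolor=red}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cont}{\mathcal C}
\newcommand{\Pd}{\mathbf P_d}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title[Polynomially convex embeddings and polynomial maps]{Polynomially convex embeddings and generic polynomial maps of real manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A short proof is given that, for $n>m$, every smooth map from a closed $m$-manifold $\M$ to $\C^n$ is a $\cont^\infty$-limit of polynomially convex embeddings whose components generate the algebra of continuous functions on $\M$. This contains the theorem of Gupta and Shafikov, which requires $n\ge\lfloor 5m/4\rfloor$, and the bound $n>m$ is sharp. The embeddings are generic polynomial maps on a real algebraic model of $\M$. The proof consists of a count of parameters and a duality argument, and does not involve CR singularities.
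\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorems of Whitney and Weierstrass, finitely many smooth functions suffice to generate the uniform algebra $\cont(\M)$ of continuous complex-valued functions on a closed smooth manifold $\M$. How many are needed is a question about convexity. The polynomial hull of a compact set $K\subset\C^n$ is
$$
\widehat K=\{z\in\C^n: |P(z)|\le \max_K|P| \text{ for every } P\in\C[z_1,\dots,z_n]\},
$$
and $K$ is polynomially convex when $\widehat K=K$. Any $n$ generators of $\cont(\M)$ map $\M$ onto such a set. Izzo and Stout \cite[Question~4]{IS} asked for {\it the least $n$ such that $\C^n$ contains a smoothly embedded polynomially convex copy of every closed $m$-manifold.}

For topological reasons one must have $n>m$, see \cite[Corollary~2.3.5]{St}. If the embedding need only be continuous, then $n=m+1$ suffices, by Vodovoz--Zaidenberg \cite{VZ}. In the smooth case, the bound $\lfloor 3m/2\rfloor$ for $m\ge2$ comes from the work of Forstneri\v c--Rosay \cite{FR} and Forstneri\v c \cite{Fo}. Gupta and Shafikov lowered it in \cite{GS1,GS2}. In \cite[Theorem~1]{GS3} they showed that, for $n\ge\lfloor5m/4\rfloor$, every embedding has a $\cont^3$-small perturbation that is polynomially convex and whose components generate $\cont(\M)$. Independently, Arosio, Samuelsson Kalm and Wold \cite{ASW1} obtained $n=m+1$ for $m\le 11$, and later $n=\lfloor5m/4\rfloor-1$ for $m\ge12$. The purpose of this paper is to give a simple proof of the theorem of Gupta and Shafikov, in the following stronger form.

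\begin{theorem}\label{T:main}
Let $\M$ be a closed smooth manifold of dimension $m\ge1$, and let $n>m$. For every smooth map $f:\M\to\C^n$, every integer $k\ge1$ and every $\eps>0$, there is a smooth embedding $\tilde f=(\tilde f_1,\dots,\tilde f_n):\M\hookrightarrow\C^n$ such that
\begin{itemize}
\item[(a)] $\|\tilde f-f\|_{\cont^k(\M)}<\eps$;
\item[(b)] the holomorphic polynomials in $\tilde f_1,\dots,\tilde f_n$ are uniformly dense in $\cont(\M)$;
\item[(c)] $\tilde f(\M)$ is polynomially convex.
\end{itemize}
\end{theorem}

Taking $k=3$ gives \cite[Theorem~1]{GS3}. Indeed, $\lfloor5m/4\rfloor>m$ for $m\ge4$. For $m\le3$ the inequality $n\ge\lfloor5m/4\rfloor$ formally also allows $n=m$, but this case has to be excluded, because of the topological obstruction above (which is also recalled in \cite{GS3}). Theorem~\ref{T:main} shows, moreover, that the answer to the question of Izzo and Stout is $m+1$ in every dimension. For $m\ge12$ this was left open in \cite{ASW1}.

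The proofs in \cite{GS3} and \cite{ASW1} are organized around the CR singularities of an embedding, the points where the tangent space contains a complex line. Transversality is used to make the singular set a totally real manifold. Then this set, and after it the whole image, is made polynomially convex by perturbation theorems that descend from L\o w--Wold \cite{LW} and Arosio--Wold \cite{AW}. To keep control of the singular set during the perturbation, \cite{GS3} uses the normal form of Coffman \cite{C} and a study of its degenerations, while \cite{ASW1} uses the $\bar\partial$-flat perturbations of \cite{ASW2}. In both papers, (b) is then deduced from (c) by a further approximation theorem.

None of these tools is used here. We prove (b) directly, and (c) follows in a few lines. By a classical theorem of Nash, we may assume that $\M\subset\R^N$ lies in an algebraic set $Z\subset\C^N$ of complex dimension $m$. We take for $\tilde f$ the restriction of a generic polynomial map $p:\C^N\to\C^n$ with complex coefficients. Such a map need not be injective on $Z$. The main observation is that its self-intersections are incompatible with complex conjugation: {\it every nonempty conjugation-invariant subset of $Z$ has a point that $p$ separates from the rest of that subset.} Now let $\mu\neq0$ be a measure on $\M$ that annihilates the polynomials in $p$. The Zariski closure $W$ of its support is conjugation-invariant. The observation yields a polynomial function $c\not\equiv0$ on $W$ all of whose polynomial multiples are polynomials in $p$. The Weierstrass theorem then gives $c\mu=0$, which contradicts the definition of $W$. Apart from Nash's theorem, which has nothing to do with convexity, only basic textbook facts are needed.

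Several ingredients have precedents. Complexifying a real-analytic parametrization in order to study hulls goes back to Wermer \cite{W}. The interaction of conjugation with the fibres of a complexified map is the basis of the work of Moser--Webster \cite{MW} on real surfaces in $\C^2$. Anderson--Izzo--Wermer \cite{AIW} prove approximation on polynomially convex real-analytic varieties by confining annihilating measures to ever smaller subvarieties. Polynomial approximations of embeddings with finite complexification are used in real algebraic geometry by Akbulut--King \cite{AK} and Banecki \cite{B}. The way Nakayama's lemma is applied in Lemma~\ref{L:cond} is standard, and can be found in the same form in \cite[\S2]{B}.
\smallskip

\noindent{\bf Organization of the paper.} Section~\ref{S:gen} establishes two properties of a generic polynomial map (Proposition~\ref{P:gen}). Section~\ref{S:app} shows that they imply polynomial approximation (Proposition~\ref{P:app}). Theorem~\ref{T:main} is deduced in Section~\ref{S:main}.
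\smallskip

\noindent{\bf Notation.} Algebraic sets $Z\subset\C^N$ may be singular or reducible. We write $\dim Z$ for the complex dimension (with $\dim\emptyset=-1$), $I(Z)$ for the ideal of polynomials vanishing on $Z$, and $\C[Z]$ for the ring of polynomial functions on $Z$. Let $\sigma(z)=\bar z$ be conjugation on $\C^N$. A set $S$ is {\em symmetric} if $\sigma(S)=S$. The complex vector space of polynomial maps $p=(p_1,\dots,p_n):\C^N\to\C^n$ of degree at most $d$ is denoted by $\Pd$, and $\C[p]$ is the unital algebra generated by $p_1,\dots,p_n$.

\section{A general position result for polynomial maps}\label{S:gen}

In this section we isolate the two properties on which the proof rests, and check that almost every polynomial map of high degree has them.

\begin{defn}
Let $p:\C^N\to\C^n$ be a polynomial map. A point $w$ of a set $S\subset\C^N$ is {\em solitary in $S$} if no other point of $S$ has the same image under $p$. The map $p$ is {\em admissible} on an algebraic set $Z\subset\C^N$ if
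\begin{itemize}
\item[(F)] $p$ is finite on $Z$, that is, $\C[Z]$ is a finitely generated $\C[p]$-module;
\item[(S)] every nonempty symmetric set $G\subset Z$ has a point that is solitary in $G$.
\end{itemize}
\end{defn}

\begin{prop}\label{P:gen}
Let $Z\subset\C^N$ be an algebraic set of dimension $m<n$, and let $d\ge 2n+1$. Then Lebesgue almost every $p\in\Pd$ is admissible on $Z$.
\end{prop}

We use the standard facts that such a set $Z$ is a finite union of smooth manifolds of real dimension at most $2m$, and that $Z\cap\R^N$ is a finite union of smooth manifolds of real dimension at most $m$ (see \cite[\S\S2.8--2.9]{BCR}). Parameters are counted by means of the next lemma.

\begin{lemma}\label{L:count}
Let $T$ be a finite union of smooth manifolds of real dimension less than $2r$. For $t\in T$, let $L_t:\Pd\to\C^r$ be a surjective linear map that depends smoothly on $t$ on each of these manifolds. Then $\bigcup_{t\in T}\ker L_t$ has measure zero in $\Pd$.
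\end{lemma}

\begin{proof}
Over each manifold, the kernels form a smooth vector bundle whose total space has real dimension less than $2r+(\dim_\R\Pd-2r)=\dim_\R\Pd$. Its image under the smooth map $(t,p)\mapsto p$ therefore has measure zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gen}]
{\bf Step 1.} {\it Almost every $p$ satisfies {\rm(F)}.} This is a form of Noether normalization. Write $g^*$ for the top-degree homogeneous part of a polynomial $g\ne0$, and let $Z_\infty$ be the common zero set of the $g^*$ with $g\in I(Z)\setminus\{0\}$. It is the cone over the part at infinity of the projective closure of $Z$, so $\dim Z_\infty\le m$. For $p\in\Pd$, let $h=(h_1,\dots,h_n)$ be its homogeneous part of degree $d$. Apply Lemma~\ref{L:count} with $T=Z_\infty\setminus\{0\}$, $r=n$ and $L_t(p)=h(t)$. It shows that, for almost every $p$, the map $h$ has no zero on $Z_\infty\setminus\{0\}$.

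For such $p$, the Nullstellensatz gives an integer $D$ such that each monomial $u$ of degree at least $D$ can be written as
$$
u=\sum_j a_jh_j+\sum_i b_ig_i^*,\qquad g_i\in I(Z),
$$
with $a_j$ and $b_i$ homogeneous of degrees $\deg u-d$ and $\deg u-\deg g_i$. Then $u-\sum a_jp_j-\sum b_ig_i$ has lower degree than $u$. So on $Z$, the monomial $u$ is a $\C[p]$-linear combination of monomials of lower degree. By induction, the monomials of degree less than $D$ generate $\C[Z]$ over $\C[p]$.
\smallskip

\noindent{\bf Step 2.} {\it For almost every $p$, each symmetric set $S\subset Z$ with $s$ points, $1\le s\le 2n+2$, has at least $s/n$ solitary points.}

A symmetric set with $s$ points consists of $a$ real points and $b$ conjugate pairs, where $a+2b=s$. Fix $a$ and $b$, and let $T$ be the set of all $s$-tuples of distinct points of the form
$$
t=(t_1,\dots,t_s)=(x_1,\dots,x_a,y_1,\bar y_1,\dots,y_b,\bar y_b),\qquad x_i\in Z\cap\R^N,\quad y_i\in Z.
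$$
This is a finite union of manifolds of real dimension at most $ma+2mb=ms$.

Fix also a partition of $\{1,\dots,s\}$ into $\ell$ blocks, of which $e<s/n$ are singletons. The other blocks have at least two elements, so $2\ell\le s+e$. Let $L_t(p)\in\C^{n(s-\ell)}$ be the list of differences $p(t_i)-p(t_j)$, where $j$ is the least element of a block and $i$ is any other element of that block. Polynomials of degree at most $d$ take arbitrary values at $s\le d+1$ distinct points, so $L_t$ is surjective. Moreover,
$$
2n(s-\ell)\ \ge\ n(s-e)\ >\ (n-1)s\ \ge\ ms .
$$
By Lemma~\ref{L:count}, $\bigcup_{t\in T}\ker L_t$ has measure zero.

There are only finitely many choices of $a$, $b$ and the partition. If the claim fails for $p$ and $S$, then the partition of $S$ into fibres of $p$ has fewer than $s/n$ singletons, so $p$ lies in one of these null sets.
\smallskip

\noindent{\bf Step 3.} {\it The conclusion of Step 2 implies {\rm(S)}.} Let $G\subset Z$ be nonempty and symmetric. Consider the nonempty symmetric sets $S\subset G$ that have at most $2n$ points, of which at most two are solitary in $S$. One example is $\{w,\bar w\}$, for any $w\in G$. Choose such an $S$ with as many points as possible. By Step 2, some point $v$ is solitary in $S$. We claim that $v$ is solitary in $G$.

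Suppose instead that $p(u)=p(v)$ for some $u\in G\setminus\{v\}$. Then $u\notin S$, and $S'=S\cup\{u,\bar u\}$ is a larger symmetric subset of $G$, with at most $2n+2$ points. Neither $u$ nor $v$ is solitary in $S'$. Thus, in passing from $S$ to $S'$, we lose the solitary point $v$ and gain at most one, namely $\bar u$. So $S'$ has at most two solitary points, and Step 2 gives $|S'|\le2n$. This contradicts the choice of $S$.
\end{proof}

\section{An approximation result for admissible maps}\label{S:app}

Throughout this section, $p:\C^N\to\C^n$ is a polynomial map that is admissible on an algebraic set $Z\subset\C^N$. We use the basic properties of finite maps: $p|_Z$ has finite fibres, and maps each algebraic subset of $Z$ onto an algebraic set of the same dimension \cite[Ch.~1, \S\S5--6]{Sh}. We also use Nakayama's lemma, in the following form \cite[Corollary~2.5]{AM}. {\it If $\fa$ is an ideal of a commutative ring $A$, and $E$ is a finitely generated $A$-module with $\fa E=E$, then $cE=0$ for some $c\in1+\fa$.}

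\begin{lemma}\label{L:cond}
Let $W\subset Z$ be a nonempty symmetric algebraic set. Put $R=\C[W]$, and let $A\subset R$ consist of the restrictions to $W$ of the elements of $\C[p]$. Then there is a nonzero $c\in A$ such that $cR\subset A$.
\end{lemma}

\begin{proof}
We first find a point that is solitary in $W$ and at which $p|_W$ is an immersion. Let $g_1,\dots,g_l$ generate $I(W)$. Let $B_0$ be the algebraic set of points of $W$ at which the differentials $dg_1,\dots,dg_l,dp_1,\dots,dp_n$ fail to span $(\C^N)^*$. At a regular point of $W$, this failure means that $dp$ is not injective on the tangent space of $W$. If $B_0$ contained an irreducible component of $W$, the rank theorem would give a fibre of $p|_W$ of positive dimension. Hence $\dim B_0<\dim W$. Define
$$
B_{j+1}=W\cap p^{-1}\big(p(B_j\cup\sigma(B_j))\big)\quad (j\ge0),\qquad G=W\setminus\bigcup_{j\ge0}B_j .
$$
Both $\sigma$ and $p$ take algebraic subsets of $W$ to algebraic sets of the same dimension, and $p(B_{j+1})=p(B_j\cup\sigma(B_j))$. By induction, every $B_j$ is algebraic of dimension less than $\dim W$. Baire's theorem, applied to a component of $W$ of top dimension, shows that $G\ne\emptyset$. By construction, $G$ is symmetric and is a union of fibres of $p|_W$. So (S) gives a point $w\notin B_0$ that is solitary in $G$, and therefore in $W$.

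Let $\fm\subset R$ be the maximal ideal of $w$, and let $\fa$ be the ideal of $A$ generated by the functions $p_j-p_j(w)$. Since $w\notin B_0$, any polynomial vanishing at $w$ agrees to first order at $w$ with a linear combination of the $g_i$ and the $p_j-p_j(w)$. Thus $\fm=\fa R+\fm^2$, and by iteration $\fm=\fa R+\fm^\nu$ for all $\nu\ge1$. Since $w$ is solitary in $W$, it is the only common zero of $\fa R$ on $W$. The Nullstellensatz then gives $\fm^\nu\subset\fa R$ for some $\nu$. Hence $\fm=\fa R$, and
$$
R=\C+\fm=A+\fa R .
$$
So the $A$-module $E=R/A$ satisfies $\fa E=E$. It is finitely generated by (F), because $R$ is a quotient of $\C[Z]$. Nakayama's lemma gives $c\in A$ with $c(w)=1$ and $cR\subset A$.
\end{proof}

\begin{prop}\label{P:app}
For every compact set $X\subset Z\cap\R^N$, the algebra $\C[p]$ is uniformly dense in $\cont(X)$.
\end{prop}

\begin{proof}
Suppose not. By the Hahn--Banach and Riesz theorems, some complex Borel measure $\mu\ne0$ on $X$ annihilates $\C[p]$. Let $W\subset Z$ be the smallest algebraic set containing $\supp\mu$. As $\supp\mu\subset\R^N$, the algebraic set $\sigma(W)$ also contains $\supp\mu$, so $W$ is symmetric. Take $c$ as in Lemma~\ref{L:cond}. For every polynomial $g$ on $\C^N$, the product $cg$ agrees on $W$ with an element of $\C[p]$, and so
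$$
\int g\,c\,d\mu=0 .
$$
Since $X\subset\R^N$, the polynomials are dense in $\cont(X)$ by the Weierstrass theorem. Therefore $c\mu=0$, and $c$ vanishes on $\supp\mu$. By the minimality of $W$, it vanishes on all of $W$. This is a contradiction.
\end{proof}

\begin{rem}
Neither (F) nor (S) can be dropped from Proposition~\ref{P:app}. Let $X$ be the real circle in $Z=\{x^2+y^2=1\}\subset\C^2$. The coordinate $\zeta=x+iy$ identifies $Z$ with $\C\setminus\{0\}$, and $\sigma$ with $\zeta\mapsto1/\bar\zeta$. The map $p=\zeta$ satisfies (S), but is not finite. The map $p=3\zeta+\zeta^{-1}$ is finite, but $p(3^j)=p(3^{-1-j})$, so the symmetric set $\{3^j:j\in\mathbb Z\}$ has no solitary point. Both maps embed $X$ in $\C$ as a Jordan curve, on which polynomial approximation fails. Steps 2 and 3 above show that chains like the one in the second example do not occur for generic $p$ once $n>m$.
\end{rem}

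\section{Proof of the main result}\label{S:main}

We use the theorem of Nash \cite{N}, in the form given to it by Tognoli (see \cite[\S14.1]{BCR}). {\it Every closed smooth manifold of dimension $m$ is diffeomorphic to a nonsingular real algebraic set of dimension $m$ in some $\R^N$.} The Zariski closure in $\C^N$ of such a set has complex dimension $m$. We may therefore assume that $\M$ is a smooth submanifold of $\R^N$ contained in an algebraic set $Z\subset\C^N$ with $\dim Z=m$. Only this weaker statement, which already follows from \cite{N}, is needed.

Let $f$, $k$ and $\eps$ be given. Since $2n>2m$, embeddings are dense among the smooth maps $\M\to\C^n$ by Whitney's theorem, and they form a $\cont^1$-open set \cite[Ch.~2]{H}. So we may assume that $f$ is an embedding, and that $\eps$ is so small that every smooth map satisfying (a) is an embedding.

Extend $f$ smoothly to $\R^N$. By the Weierstrass theorem with derivatives, there is a polynomial map $q:\C^N\to\C^n$ with $\|q-f\|_{\cont^k(\M)}<\eps$. Fix $d\ge\max\{\deg q,\,2n+1\}$. The set
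$$
\{p\in\Pd:\|p-f\|_{\cont^k(\M)}<\eps\}
$$
is open and nonempty. By Proposition~\ref{P:gen}, it contains a map $p$ that is admissible on $Z$. Then $\tilde f=p|_\M$ is an embedding that satisfies (a), and Proposition~\ref{P:app} with $X=\M$ gives (b).

It remains to prove (c). Let $z\in\C^n\setminus\tilde f(\M)$. The functions $u_j=\overline{(\tilde f_j-z_j)}\,/\,|\tilde f-z|^2$ are continuous on $\M$, and $\sum_j u_j\,(\tilde f_j-z_j)=1$. By (b), we can choose polynomials $Q_j$ with $Q_j\circ\tilde f$ so close to $u_j$ that
$$
P(\zeta)=1-\sum_{j=1}^nQ_j(\zeta)(\zeta_j-z_j)
$$
satisfies $|P|\le1/2$ on $\tilde f(\M)$. Since $P(z)=1$, the point $z$ is not in the polynomial hull of $\tilde f(\M)$. Hence $\tilde f(\M)$ is polynomially convex, and Theorem~\ref{T:main} follows. \qed

\end{document}
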